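\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hc}{\dot H^{s_c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Intercritical NLS]{Low regularity global solutions for the defocusing intercritical NLS in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation $i\pa_tu+\Delta u=|u|^{2k}u$ on $\R^d$, with $k=1$ when $d=3$ and with any integer $k\geq2$ when $d=2$. We prove global well-posedness and scattering in $H^s$ for every $s$ above the scaling exponent $s_c=\frac d2-\frac1k$, without any symmetry assumption. For the cubic equation on $\R^3$ this is the range $s>\frac12$. The result extends to data whose regularity exceeds the critical one only by a Fourier weight $\exp(C\sqrt{\log|\xi|})$. As in the work of Colliander--Rapha\"el and Sun--Zheng on rough blowup solutions, an almost conservation law and a flux computation are run in a single bootstrap. Here the weight in the flux computation is built from the truncated energy density of the solution itself.
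\end{abstract}

\maketitle

\section{Introduction}

\noindent
The subject of this paper is the Cauchy problem for the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases}
(i\pa_t+\Delta)u=F(u):=|u|^{2k}u,\quad (t,x)\in\R\times\R^d,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u$ is complex valued and
\begin{equation}\label{cases}
d=3,\ k=1,\qquad\text{or}\qquad d=2,\ k\in\{2,3,4,\dots\}.
\end{equation}
In dimensions $d\geq2$, these are all the integers $k$ lying strictly between the mass-critical and the energy-critical values. We assume \eqref{cases} throughout.

The set of solutions is preserved by the following transformations:

$\bullet$ {\bf Translations:} $u(t,x)\mapsto u(t+t_0,x+x_0)$;

$\bullet$ {\bf Time reversal:} $u(t,x)\mapsto\bar u(-t,x)$;

$\bullet$ {\bf Scaling:} $u(t,x)\mapsto R^{-1/k}u(t/R^2,x/R)$, for $R>0$.

\noindent
The scaling does not change the norms $\|u_0\|_{\Hc}$ and $\|u\|_{L^q_{t,x}}$, where
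\[
s_c=\frac d2-\frac1k\in\Big[\frac12,1\Big),\qquad q=k(d+2).
\]
Smooth solutions conserve
\begin{align*}
&\textbf{Mass:}\quad M(u)=\int_{\R^d}|u|^2\,dx,\\
&\textbf{Energy:}\quad E(u)=\int_{\R^d}e(u)\,dx,\qquad e(u)=\frac12|\nabla u|^2+\frac1{2k+2}|u|^{2k+2}.
\end{align*}
The scaling multiplies these by $R^{2s_c}$ and $R^{2s_c-2}$ respectively.

Problem \eqref{nls} is locally well-posed in $H^s$ for $s\geq s_c$, by Cazenave and Weissler \cite{CaW}, and ill-posed for $s<s_c$, by Christ, Colliander and Tao \cite{CCT}. We say that a global solution \emph{scatters} in $H^s$ if there are $u_\pm\in H^s$ with
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^s}=0.
\]
In the case $s\geq1$, all solutions are global and scatter, by Ginibre and Velo \cite{GV85} for $d=3$ and Nakanishi \cite{Nak} for $d=2$.

In the case $s<1$ the energy may be infinite, and it is a long-standing conjecture that the same conclusion holds down to $s_c$. For the cubic equation on $\R^3$, Bourgain \cite{Bou} proved global existence for $s>\frac{11}{13}$. Colliander, Keel, Staffilani, Takaoka and Tao introduced the $I$-method and reached $s>\frac56$ in \cite{CKSTT02}, and then $s>\frac45$, with scattering, in \cite{CKSTT04}. Dodson \cite{Dod13} lowered this to $s>\frac57$. The best earlier results known to us are collected in the next theorem.

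\begin{theorem}[Earlier results]\label{thm:known}
The solution of \eqref{nls} with data $u_0\in H^s$ is global and scatters in each of the following cases.

$(i)$ {\bf Dimension three} (Su \cite{Su}): $s>\frac{49}{74}$.

$(ii)$ {\bf Dimension two} (Colliander, Grillakis and Tzirakis \cite{CGT}): $s>1-\frac1{4k-3}$.

$(iii)$ {\bf Radial data} (Dodson \cite{Dod19}): $u_0$ is radial and $s>s_c$.
\end{theorem}

\begin{remark}
At the critical regularity, scattering is known for solutions that are assumed to stay bounded in $\dot H^{1/2}$; see Kenig and Merle \cite{KM} for $d=3$ and Yu \cite{Yu} for $d=k=2$. Dodson \cite{Dod22} obtained global existence for $d=3$ and data in a critical Sobolev space based on $L^p$ with $p<2$.
\end{remark}

Our main result covers the whole subcritical range for general data.

\begin{theorem}[Global well-posedness and scattering for $s>s_c$]\label{thm:main}
Let $s>s_c$ and $u_0\in H^s(\R^d)$. Then the solution of \eqref{nls} is global, is bounded in $H^s$, and scatters in $H^s$. Moreover
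\begin{equation}\label{poly}
\|u\|_{L^q(\R\times\R^d)}\leq C(1+\|u_0\|_{H^s})^{C},\qquad C=C(d,k,s).
\end{equation}
\end{theorem}

The proof needs less than a power of extra regularity, and global existence does not require finite mass.

\begin{theorem}[Almost critical data]\label{thm:weight}
There is $A=A(d,k)$ with the following property. Let $u_0\in\Hc(\R^d)$ satisfy
\begin{equation}\label{weighted}
\int_{\R^d}|\xi|^{2s_c}\exp\Big(A\sqrt{\log(2+|\xi|)}\Big)|\widehat{u_0}(\xi)|^2\,d\xi<\infty.
\end{equation}
Then the solution of \eqref{nls} is global. If also $u_0\in L^2$, then $u\in L^q(\R\times\R^d)$ and $u$ scatters in $H^{s_c}$.
\end{theorem}

\begin{remark}
We do not reach the endpoint of arbitrary data in $\Hc$. The polynomial form of $F$ is used in Lemmas \ref{lem:para} and \ref{lem:comm}. The condition $d\geq2$ gives $s_c\geq\frac12$, which is used in Lemma \ref{lem:count}, and it is needed again in Lemma \ref{lem:weight}$(iii)$.
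\end{remark}

\subsection{Outline of the proof of Theorems \ref{thm:main} and \ref{thm:weight}}

Our frequency truncation follows the scheme by which Colliander and Rapha\"el \cite{CR}, and then Sun and Zheng \cite{SZ}, proved the $H^s$ stability of log-log blowup for the mass-critical equation; see \cite{MMSZ} for the full range $s>0$ in dimensions $d\geq3$. In that scheme the solution is truncated well above the frequency at which it concentrates. The truncated energy is then negligible at that scale, and its increments are controlled by a commutator estimate, which in \cite{SZ} is that of Visan and Zhang \cite{VZ}. The almost conservation law is bootstrapped together with virial and flux inequalities, which control the radiation leaving the bubble.

Our proof also has a flux inequality, but for \eqref{nls} there is no bubble on which to centre a weight. We use as the weight the energy density of the low frequency part $w$ of the solution, integrated over hyperplanes. It has three properties:
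\begin{itemize}
\item it dominates the potential $|w|^{2k}$, up to a logarithm and a small error;
\item its total integral is small;
\item up to a commutator, it moves more slowly than the high frequency waves.
\end{itemize}
A high frequency wave therefore crosses it only once, however long the time interval is. The commutator is quadratic in the high frequencies, and is bounded by the same interaction that the flux inequality controls. This leads to an induction in which raising the frequency by a constant factor lengthens the admissible time intervals by a large factor. At the end we never have to add up energy increments over the local well-posedness intervals, which is the step that restricts $s$ in the usual $I$-method.

Several ingredients have close precedents. The induction is modelled on the long time Strichartz estimates of Dodson \cite{Dod12,Dod16,Dod19}. The flux inequality is a bilinear virial identity in the sense of Planchon and Vega \cite{PV}; such identities were used with frequency localized mass densities in \cite{Dod16} and by Ifrim and Tataru \cite{IT}. Mass and energy densities are played against each other in Tao's monotonicity formula for the generalized KdV equation \cite{Tao}. We use the flux inequality as a smoothing estimate in the sense of Kato \cite{Kato}.

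Let $P_{\leq R}$ and $P_{>R}=1-P_{\leq R}$ be the smooth frequency cutoffs of Section \ref{sec:not}, and put
\[
\Phi(R)=R^{2s_c-2}E(P_{\leq R}u_0)+\|P_{>R}u_0\|_{\Hc}^2.
\]
Both theorems follow from the next scale invariant statement.

\begin{proposition}[A criterion for spacetime bounds]\label{prop:main}
There is $A_0=A_0(d,k)$ such that the following holds. Let $u_0\in\Hc$, $0<T\leq\infty$, $R>0$ and $m\geq3$. Suppose that
\begin{equation}\label{crit}
\min\big\{R^2T,\ R^{2s_c}M(u_0)\big\}\leq m,\qquad\Phi(R)<\exp\big(-A_0\sqrt{\log m}\big).
\end{equation}
Then the solution exists on $[0,T)$ and $\|u\|_{L^q([0,T)\times\R^d)}\lesssim m^{1/2}$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:weight}]
Sobolev embedding and interpolation give
\begin{equation}\label{GN}
E(f)\lesssim\|\nabla f\|_{L^2}^2\big(1+\|f\|_{\Hc}^{2k}\big).
\end{equation}
Hence
\[
\Phi(R)\lesssim\big(1+\|u_0\|_{\Hc}^{2k}\big)\int\min\{1,|\xi|/R\}^{2-2s_c}|\xi|^{2s_c}|\widehat{u_0}|^2\,d\xi.
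\]
In both theorems we take $m=R^3$ with $R$ large.

Let $A=2A_0$ and $\omega(\tau)=\exp(A\sqrt{\log(2+\tau)})$. For $\tau\leq R$ we have
\[
\omega(R)/\omega(\tau)\leq\exp\big(A\sqrt{\log(R/\tau)}\big)\lesssim(R/\tau)^{2-2s_c}.
\]
So \eqref{weighted} implies $\Phi(R)\leq C(u_0)/\omega(R)$. Since $2>\sqrt3$, the second condition in \eqref{crit} holds for all large $R$. The first holds for large $R$ if $T$ is finite, or if $T=\infty$ and $u_0\in L^2$. Time reversal and Lemma \ref{lem:lwp} below give Theorem \ref{thm:weight}.

If $u_0\in H^s$, put $s'=\min\{s,1\}$ and $B=2+\|u_0\|_{H^s}$. Then $\Phi(R)\lesssim B^{2k+2}R^{-2(s'-s_c)}$. Thus \eqref{crit} holds with $T=\infty$ and $R=B^{C}$, for a large $C=C(d,k,s)$. This gives \eqref{poly}, and the other assertions of Theorem \ref{thm:main} follow from Lemma \ref{lem:lwp}.
\end{proof}

It remains to prove Proposition \ref{prop:main}. By scaling we take $R=1$. We may also assume that $T<\infty$ and $u_0\in H^\infty$. Indeed, the functions $P_{\leq n}P_{>1/n}u_0$ converge to $u_0$ in $\Hc$, and they satisfy \eqref{crit} for large $n$ by \eqref{GN}. A uniform $L^q$ bound for their solutions passes to $u$ by Lemma \ref{lem:lwp}$(i)$, and then Lemma \ref{lem:lwp}$(ii)$ applies.

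Let $K=K(d,k)$ be the power of two fixed in \eqref{K}, and let $J_0=J_0(d,k)$ be a large constant, chosen last. Define
\begin{equation}\label{param}
J=\big\lceil J_0\sqrt{\log m}\,\big\rceil,\qquad N=K^{J+1},\qquad\delta=N^{-8},\qquad\theta=N^{-5}.
\end{equation}
If $J_0$ is large, then $N$ is as large as we wish, and
\begin{equation}\label{mN}
\log m\leq N,\qquad m^q\leq N^J.
\end{equation}
We set $A_0=72J_0\log K$, so that \eqref{crit} implies
\begin{equation}\label{data}
\min\{T,M(u_0)\}\leq m,\qquad E(P_{\leq1}u_0)+\|P_{>1}u_0\|_{\Hc}^2\leq\delta^3.
\end{equation}
Writing $P_{\leq N}u_0=P_{\leq1}u_0+P_{\leq N}P_{>1}u_0$ and using \eqref{GN}, we obtain
\begin{equation}\label{dataN}
E(P_{\leq N}u_0)+\|P_{>N}u_0\|_{\Hc}^2\lesssim N^2\delta^3=N^{-6}\delta^2.
\end{equation}

Let $0<T^+\leq T$. Our bootstrap assumption is
\begin{equation}\label{boot}
E(P_{\leq N}u(t))+\|P_{>N}u(t)\|_{\Hc}^2\leq\delta^2\qquad\text{for }t\in[0,T^+].
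\end{equation}

\begin{lemma}[Bootstrap lemma]\label{lem:boot}
If \eqref{boot} holds, then it holds with $\frac12\delta^2$ in place of $\delta^2$, and $\|u\|_{L^q([0,T^+]\times\R^d)}\lesssim m^{1/2}$.
\end{lemma}

By \eqref{dataN} and continuity in time, this lemma allows us to take $T^+=T$, and Proposition \ref{prop:main} follows. From now on $u$ is a smooth solution satisfying \eqref{data} and \eqref{boot}, and $I$ denotes a compact subinterval of $[0,T^+]$.

\begin{remark}
Let $t\in[0,T^+]$ and let $1\leq L\leq N$ be dyadic. Either $L=N$ or $P_{\leq L}=P_{\leq L}P_{\leq N}$. Therefore \eqref{boot} and Bernstein's inequality give
\begin{equation}\label{low}
E(P_{\leq L}u)\lesssim\delta^2,\qquad\|P_{\leq L}u\|_{L^\infty_x}\leq C(N^d\delta^2)^{\frac1{2k+2}}\leq1.
\end{equation}
Splitting $u=P_{\leq N}u+P_{>N}u$, we also obtain
\begin{equation}\label{high}
\big\|\min\{|\xi|,|\xi|^{s_c}\}\,\widehat u(t)\big\|_{L^2}\lesssim\delta,\qquad\text{and so}\qquad\|P_{>1}u(t)\|_{\Hc}\lesssim\delta.
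\end{equation}
\end{remark}

\section{Notation and almost conservation law}

\subsection{Some notation}\label{sec:not}
The constants implicit in $\lesssim$ and $\sim$ depend only on $d$ and $k$. In the proof of Lemma \ref{lem:boot} they are independent of $J_0$, so they can be absorbed by any positive power of $N$. Spacetime norms are taken over $I\times\R^d$ unless another set is indicated. The \emph{spectrum} of a function is the support of its spatial Fourier transform.

Fix a smooth radial function $0\leq\varphi\leq1$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The operator $P_{\leq L}$ has symbol $\varphi(\xi/L)$, and $P_L=P_{\leq L}-P_{\leq L/2}$. We abbreviate $u_{\leq L}=P_{\leq L}u$, and likewise $u_{>L}$ and $u_L$. The letters $\lambda,\Lambda,\Lambda'$ denote powers of two. We also fix a power of two $\ell=\ell(k)\ge 16k$.

Put $r=\frac{2(d+2)}d$, so that
\begin{equation}\label{holder}
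\frac1{d+2}+\frac1r=\frac12,\qquad\frac1{d+2}+\frac12=\frac1{r'},\qquad\big\||f|^k\big\|_{L^{d+2}_{t,x}}=\|f\|_{L^q_{t,x}}^k.
\end{equation}
We use a Strichartz norm, and a seminorm which measures the interaction with translates of the solution $u$:
\[
\|v\|_{S(I)}=\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^r_{t,x}},\qquad
\|v\|_{W(I)}=\sup_{y\in\R^d}\big\||u(t,x+y)|^k\,v(t,x)\big\|_{L^2_{t,x}}.
\]
For $\lambda\geq1$ define
\[
\cS_\lambda(I)=\Big(\sum_{\Lambda>\lambda}\Lambda^{2s_c}\|u_\Lambda\|_{S(I)}^2\Big)^{\frac12},\qquad
\cZ_\lambda(I)=\Big(\sum_{\Lambda>\lambda}\Lambda^{2s_c}\|u_\Lambda\|_{W(I)}^2\Big)^{\frac12}.
\]
These quantities are nonincreasing in $\lambda$ and subadditive in $I$. They satisfy
\begin{equation}\label{embed}
\|u_{>\lambda}\|_{L^\infty_t\Hc}+\|u_{>\lambda}\|_{L^q_{t,x}}\lesssim\cS_\lambda(I),\qquad\|u_{>\lambda}\|_{W(I)}\lesssim\cZ_\lambda(I).
\end{equation}
To see the $L^q$ bound, define $\tilde q$ by $\frac2q+\frac d{\tilde q}=\frac d2$. Since $q\geq r$, Bernstein's inequality and interpolation give $\|u_\Lambda\|_{L^q_{t,x}}\lesssim\Lambda^{s_c}\|u_\Lambda\|_{L^q_tL^{\tilde q}_x}\lesssim\Lambda^{s_c}\|u_\Lambda\|_{S(I)}$, and the Littlewood--Paley inequality sums these bounds. The other two bounds follow from Plancherel's theorem and from the Cauchy--Schwarz inequality.

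\subsection{Nonlinear estimates}

\begin{lemma}\label{lem:para}
For every $\Lambda$, put
\[
f^\Lambda=F(u)-F(u_{\leq\Lambda/\ell}),\qquad U^\Lambda=|u|^k+|u_{\leq\Lambda/\ell}|^k,\qquad g^\Lambda=U^\Lambda|u_{>\Lambda/\ell}|.
\]
Then $F(u)-f^\Lambda$ has spectrum in $|\xi|\leq\frac38\Lambda$, so that $P_\Lambda F(u)=P_\Lambda f^\Lambda$. Moreover
\[
|f^\Lambda|\lesssim U^\Lambda g^\Lambda,\qquad\|g^\Lambda\|_{L^2_{t,x}}\lesssim\|u_{>\Lambda/\ell}\|_{W(I)}.
\]
\end{lemma}

\begin{proof}
The spectrum of $F(u_{\leq\Lambda/\ell})$ lies in $|\xi|\leq(4k+2)\Lambda/\ell\leq\frac38\Lambda$. The pointwise bound is the mean value theorem. By Jensen's inequality, $|u_{\leq\Lambda/\ell}|^k$ is at most a constant times an average of translates of $|u|^k$. The last bound then follows from Minkowski's inequality.
\end{proof}

The next estimate shows that the commutator between $F$ and a frequency cutoff is quadratic in the high frequencies when it is tested against the gradient of a localized energy.

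\begin{lemma}[Commutator estimate]\label{lem:comm}
Let $1\leq\lambda\leq N/\ell$, $P=P_{\leq\ell\lambda}$ and $w=Pu$. There is a function $\sigma_\lambda(t)\geq0$ with
\begin{equation}\label{sigma}
\int_I\sigma_\lambda(t)\,dt\lesssim\lambda^2\cZ_\lambda(I)^2
\end{equation}
for which the following holds. Let $\psi$ be a real function on $\R^d$ with $|\psi|\leq1$ and spectrum in $|\xi|\leq\lambda$, and put
\[
G(f)=\psi\,(F(f)-\Delta f)-\nabla\psi\cdot\nabla f.
\]
Then for every $t\in[0,T^+]$,
\[
\Big|\int\overline{\big(PF(u)-F(w)\big)}\,G(w)\,dx\Big|\leq\sigma_\lambda(t).
\]
\end{lemma}

\begin{proof}
Put $\cA f=|f|+\big(\lambda^d\langle\lambda\,\cdot\rangle^{-d-1}\big)*|f|$. Then $\cA\cA f\lesssim\cA f$. The operators $P$ and $P_{\leq\lambda}$, and their compositions with $\lambda^{-1}\nabla$ and $\lambda^{-2}\Delta$, are dominated pointwise by a constant times $\cA$.

Write $u^\flat=u_{\leq\lambda}$ and $u^\sharp=u_{>\lambda}$, so that $w=u^\flat+Pu^\sharp$. By \eqref{low}, $|w|\leq1$ and $|u^\flat|\leq1$. By Bernstein's inequality, $|\nabla\psi|\lesssim\lambda$. Hence, with $G^\flat=G(u^\flat)$ and $G^\sharp=G(w)-G^\flat$,
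\begin{equation}\label{Gbounds}
|G^\flat|\lesssim\lambda^2\cA u,\qquad|G^\sharp|+|PG^\sharp|\lesssim\lambda^2\cA u^\sharp.
\end{equation}
Both $F(u^\flat)$ and $G^\flat$ have spectrum in $|\xi|\leq(4k+3)\lambda$, so $P$ leaves them unchanged.

{\bf The contribution of $G^\sharp$.} We have
\[
PF(u)-F(w)=P\big(F(u)-F(u^\flat)\big)-\big(F(w)-F(u^\flat)\big),
\]
and both differences on the right are $O\big((\cA u)^{2k}\cA u^\sharp\big)$. We move $P$ onto $G^\sharp$ and use \eqref{Gbounds}. The contribution is at most
\[
\frac12\sigma_\lambda(t),\qquad\text{where}\quad\sigma_\lambda(t):=C\lambda^2\int(\cA u)^{2k}(\cA u^\sharp)^2\,dx
\]
and $C$ is large enough.

{\bf The contribution of $G^\flat$.} It equals $\int\overline{(F(u)-F(w))}\,G^\flat$. Expanding $F(u)$ and $F(w)$ about $u^\flat$ gives
\[
F(u)-F(w)=F_z(u^\flat)(u-w)+F_{\bar z}(u^\flat)\overline{(u-w)}+O\big((\cA u)^{2k-1}(\cA u^\sharp)^2\big).
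\]
The function $u-w$ has spectrum in $|\xi|\geq\ell\lambda$. The products of $G^\flat$ with $\overline{F_z(u^\flat)}$ and with $\overline{F_{\bar z}(u^\flat)}$ have spectrum in $|\xi|\leq(8k+3)\lambda<\ell\lambda$. So the two linear terms contribute zero. By \eqref{Gbounds}, the remainder contributes at most $\frac12\sigma_\lambda(t)$.

Finally, Jensen's inequality gives $(\cA u)^{2k}\lesssim\cA(|u|^{2k})$ and $(\cA u^\sharp)^2\lesssim\cA(|u^\sharp|^2)$. Thus $\int_I\sigma_\lambda$ is bounded by $C\lambda^2$ times an average over $y,y'$ of
\[
\int_I\int|u(t,x+y)|^{2k}|u^\sharp(t,x+y')|^2\,dx\,dt\leq\|u_{>\lambda}\|_{W(I)}^2.
\]
Now \eqref{sigma} follows from \eqref{embed}.
\end{proof}

\subsection{Strichartz estimates and local well-posedness}

We quote three known results.

\begin{lemma}[Strichartz estimate, see \cite{Caz}]\label{lem:str}
If $(i\pa_t+\Delta)v=f$ on $I\times\R^d$ and $t_0\in I$, then $\|v\|_{S(I)}\lesssim\|v(t_0)\|_{L^2}+\|f\|_{L^{r'}_{t,x}}$.
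\end{lemma}

\begin{lemma}[Local theory, \cite{CaW}; see also \cite{Caz,KM}]\label{lem:lwp}
For $u_0\in\Hc$ there is a unique maximal solution $u\in C((T_-,T_+);\Hc)$ of \eqref{nls} such that $u\in L^q_{t,x}$ and $|\nabla|^{s_c}u\in L^r_{t,x}$ on compact time intervals. It has the following properties.

$(i)$ If $u_0^n\to u_0$ in $\Hc$, then the corresponding solutions converge to $u$ in $L^q_{t,x}$ on compact subintervals of $(T_-,T_+)$.

$(ii)$ If $T_+<\infty$, then $\|u\|_{L^q([0,T_+)\times\R^d)}=\infty$.

$(iii)$ If $u_0\in H^s$ with $s\geq s_c$, then $u\in C((T_-,T_+);H^s)$. If moreover $u$ is global and belongs to $L^q(\R\times\R^d)$, then it is bounded in $H^s$ and scatters in $H^s$.

$(iv)$ If $u_0\in H^\infty$, then $u$ is global and smooth.
\end{lemma}

\begin{lemma}[Interaction Morawetz inequality, \cite{CKSTT04,CGT,PV}]\label{lem:mor}
Let $p=4$ if $d=3$, and $p=8$ if $d=2$. Every $H^\infty$ solution of \eqref{nls} satisfies
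\[
\int_I\|u(t)\|_{L^p}^4\,dt\lesssim M(u_0)\sup_{t\in I}\|u(t)\|_{\dot H^{1/2}}^2.
\]
\end{lemma}

We measure the size of a time interval by the additive quantity
\[
n(I)=\delta^{-q}\|u_{\leq1}\|_{L^q(I\times\R^d)}^q.
\]
It counts the local well-posedness intervals contained in $I$. A crude bound on it is enough.

\begin{lemma}[Number of local intervals]\label{lem:count}
We have $\|u_{\leq1}\|_{L^q([0,T^+]\times\R^d)}\lesssim m^{1/2}$ and $n([0,T^+])\leq N^{2J}$. If $d=3$, then also $\|u_{\leq N}\|_{L^4([0,T^+]\times\R^3)}^4\lesssim m^2$.
\end{lemma}

\begin{proof}
Suppose first that $T\leq m$. Since $q\geq2k+2$, \eqref{low} gives $\|u_{\leq1}(t)\|_{L^q}\lesssim1$. When $d=3$ it also gives $\|u_{\leq N}(t)\|_{L^4}\lesssim1$. Integrating in time proves the two spacetime bounds.

Suppose next that $M(u_0)\leq m$. Since $s_c\geq\frac12$, \eqref{high} gives $\|u(t)\|_{\dot H^{1/2}}^2\lesssim m$. By Lemma \ref{lem:mor}, $\int_0^{T^+}\|u\|_{L^p}^4\,dt\lesssim m^2$, which contains the last assertion. Since $q\geq p\geq4$, Bernstein's inequality gives
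\[
\|u_{\leq1}(t)\|_{L^q}^q\lesssim\|u(t)\|_{L^2}^{q-4}\|u(t)\|_{L^p}^4.
\]
The time integral of the right side is $O(m^{q/2})$.

In both cases $n([0,T^+])\lesssim N^{8q}m^{q/2}$. By \eqref{mN} this is at most $N^{2J}$ when $J_0$ is large.
\end{proof}

\begin{lemma}[Estimates on one local interval]\label{lem:local}
If $n(I)\leq1$, then
\[
\|u\|_{L^q_{t,x}}+\cS_1(I)\lesssim\delta,\qquad\cZ_1(I)\lesssim\delta^2.
\]
\end{lemma}

\begin{proof}
Let $t_0=\min I$ and $\beta_\Lambda=\min\{\Lambda,\Lambda^{s_c}\}$. Put $X=\big(\sum_{\Lambda\in2^{\mathbb Z}}\beta_\Lambda^2\|u_\Lambda\|_{S(I)}^2\big)^{1/2}$. By Lemmas \ref{lem:para} and \ref{lem:str} and by \eqref{holder},
\[
\|u_\Lambda\|_{S(I)}\lesssim\|u_\Lambda(t_0)\|_{L^2}+\|u\|_{L^q_{t,x}}^{2k}\sum_{\Lambda'>\Lambda/\ell}\|u_{\Lambda'}\|_{S(I)}.
\]
In this sum $\beta_\Lambda/\beta_{\Lambda'}\lesssim(\Lambda/\Lambda')^{s_c}$. Also $\|u\|_{L^q_{t,x}}\lesssim\delta+X$, by \eqref{embed}. Young's inequality and \eqref{high} therefore give $X\lesssim\delta+(\delta+X)^{2k}X$. The same holds on every interval $[t_0,t]\subset I$, and $X$ is continuous in $t$ because $u$ is smooth. Hence $X\lesssim\delta$. Finally, $\cZ_1(I)\leq\|u\|_{L^q_{t,x}}^k\cS_1(I)\lesssim\delta^2$.
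\end{proof}

\subsection{Almost conservation law}

\begin{proposition}[Local almost conservation of the energy]\label{prop:acl}
Let $\lambda,w,\psi$ be as in Lemma \ref{lem:comm}. Put $D=F(w)-\Delta w$ and $\mathbf j=-\Im(\bar D\,\nabla w)$. Then
\begin{equation}\label{acl}
\Big|\frac d{dt}\int\psi\,e(w)\,dx+\int\nabla\psi\cdot\mathbf j\,dx\Big|\leq\sigma_\lambda(t).
\end{equation}
In particular, for $t_1,t_2\in I$,
\begin{equation}\label{aclglobal}
|E(w(t_2))-E(w(t_1))|\lesssim\lambda^2\cZ_\lambda(I)^2.
\end{equation}
\end{proposition}

\begin{proof}
With $\mathcal C=PF(u)-F(w)$, we have $\pa_tw=-i(D+\mathcal C)$. An integration by parts gives
\[
\frac d{dt}\int\psi\,e(w)\,dx=\Re\int\overline{\pa_tw}\,G(w)\,dx=\Re\int i(\bar D+\bar{\mathcal C})\,G(w)\,dx.
\]
Since $G(w)=\psi D-\nabla\psi\cdot\nabla w$, the term containing $\bar D$ equals $-\int\nabla\psi\cdot\mathbf j$. The term containing $\bar{\mathcal C}$ is bounded by Lemma \ref{lem:comm}. To get \eqref{aclglobal}, take $\psi=1$ and use \eqref{sigma}.
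\end{proof}

\section{Proof of Proposition \ref{prop:main}}

We now prove Lemma \ref{lem:boot}. In Sections \ref{sec:weight} and \ref{sec:disp} we fix $1\leq\lambda\leq N/\ell$ and an interval $I$ such that
\begin{equation}\label{hyp}
\cS_\lambda(I)\leq\theta,\qquad\cZ_\lambda(I)\leq\theta^2,
\end{equation}
and we write $w=u_{\leq\ell\lambda}$. No assumption is made on the length of $I$ or on $n(I)$.

\subsection{Control of the weight}\label{sec:weight}

Fix a function $\phi>0$ on $\R$ with spectrum in $[-\frac12,\frac12]$, such that $\phi(\tau)\sim\langle\tau\rangle^{-2}$ and $\int\phi^2=1$. A multiple of $\langle\cdot\rangle^{-2}*|\chi|^2$ will do, where $\chi\neq0$ is a Schwartz function with spectrum in $[-\frac14,\frac14]$. The function $\kappa(\tau)=\lambda\phi(\lambda\tau)^2$ has integral one and spectrum in $[-\lambda,\lambda]$, and
\begin{equation}\label{slow}
\kappa(\tau+z)\lesssim\langle\lambda z\rangle^4\kappa(\tau).
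\end{equation}
For $1\leq j\leq d$ and $\tau\in\R$, define
\begin{equation}\label{rho}
\rho_j(t,\tau)=\delta^{-2}\int_{\R^d}\kappa(\tau-y_j)\,e(w)(t,y)\,dy,\qquad a_j(t,\tau)=\int_{-\infty}^\tau\rho_j(t,\tau')\,d\tau'.
\end{equation}

\begin{lemma}[Properties of the weight]\label{lem:weight}
The following hold for $t\in I$.

$(i)$ {\bf Size:} $0\leq a_j\lesssim1$ and $\rho_j(t,\tau+z)\lesssim\langle\lambda z\rangle^4\rho_j(t,\tau)$.

$(ii)$ {\bf Speed:} there are $C_0=C_0(d,k)$ and a function $\sigma(t)\geq0$ such that
\[
|\pa_ta_j|\leq C_0\lambda\rho_j+\sigma(t),\qquad\int_I\sigma\,dt\lesssim1.
\]

$(iii)$ {\bf Domination:} there is $b_j\geq0$ such that
\[
|w(t,x)|^k\lesssim\theta\rho_j(t,x_j)^{1/2}+b_j(t,x),\qquad\|b_j\|_{L^{d+2}_{t,x}}\lesssim\theta.
\]
\end{lemma}

\begin{proof}
We take $j=1$ and write $y=(y_1,y')$. Part $(i)$ follows from \eqref{low} and \eqref{slow}.

{\bf Proof of $(ii)$.} Apply \eqref{acl} with $\psi(y)=\int_{-\infty}^{\tau-y_1}\kappa$. This function takes values in $[0,1]$ and has spectrum in $|\xi|\leq\lambda$. We obtain
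\[
|\pa_ta_1(t,\tau)|\leq\delta^{-2}\int\kappa(\tau-y_1)|\mathbf j(t,y)|\,dy+\sigma(t),\qquad\sigma=\delta^{-2}\sigma_\lambda.
\]
By \eqref{sigma} and \eqref{hyp}, $\int_I\sigma\lesssim\delta^{-2}N^2\theta^4=N^{-2}$.

Next, $|\mathbf j|\leq|\Delta w||\nabla w|+|w|^{2k+1}|\nabla w|$. Since $|w|\leq1$, the second term is at most $|w|^{k+1}|\nabla w|\lesssim e(w)$. For the first term, $\Delta w$ is the convolution of $\nabla w$ with $\lambda^{d+1}\eta(\lambda\,\cdot)$, where $\eta$ is a fixed Schwartz vector field. So \eqref{slow} gives
\[
\int\kappa(\tau-y_1)|\Delta w|^2\,dy\lesssim\lambda^2\int\kappa(\tau-y_1)|\nabla w|^2\,dy.
\]
By the Cauchy--Schwarz inequality, $\delta^{-2}\int\kappa(\tau-y_1)|\mathbf j|\,dy\lesssim\lambda\rho_1(t,\tau)$.

{\bf Proof of $(iii)$.} A function $h$ with spectrum in $|\xi|\leq2\ell\lambda$ is reproduced by convolution in $x_1$ with a kernel that is $O(\kappa)$. By Jensen's inequality,
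\begin{equation}\label{repro}
|h(x)|^{2k}\lesssim\int_\R\kappa(x_1-y_1)\sup_{y'}|h(y_1,y')|^{2k}\,dy_1.
\end{equation}

Let $d=2$. Since $k\geq2$ and $|w|\leq1$,
\[
\sup_{y_2}|w|^{2k}\leq2k\int|w|^{2k-1}|\pa_2w|\,dy_2\leq2k\int|w|^{k+1}|\pa_2w|\,dy_2\lesssim\int e(w)\,dy_2.
\]
By \eqref{repro}, $|w|^{2k}\lesssim\delta^2\rho_1\leq\theta^2\rho_1$, and we take $b_1=0$.

Let $d=3$, so that $k=1$. Put $\epsilon=(\delta/m)^{11}$, and let $w'$ be obtained from $w$ by the multiplier $\varphi((0,\xi')/\epsilon)$. For fixed $y_1$, the function $(w-w')(y_1,\cdot)$ on $\R^2$ has spectrum in $\epsilon\leq|\xi'|\leq2N$. As in the Brezis--Gallouet inequality, Fourier inversion and the Cauchy--Schwarz inequality give
\[
\sup_{y'}|w-w'|^2\lesssim\Big(\int_{\epsilon\leq|\xi'|\leq2N}\frac{d\xi'}{|\xi'|^2}\Big)\int|\nabla_{y'}w|^2\,dy'\lesssim N\int e(w)\,dy'.
\]
Here we used $\log(2N/\epsilon)\lesssim N$, which follows from \eqref{mN}. By \eqref{repro}, $|w-w'|^2\lesssim N\delta^2\rho_1\leq\theta^2\rho_1$.

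We take $b_1=|w'|$. The spectrum of $w'$ lies in a box of volume $O(\epsilon^2N)$. So Bernstein's inequality and \eqref{low} give $\|w'\|_{L^\infty_{t,x}}\lesssim(\epsilon^2N)^{1/4}$. By Lemma \ref{lem:count},
\[
\|w'\|_{L^5_{t,x}}^5\leq\|w'\|_{L^\infty_{t,x}}\|w'\|_{L^4_{t,x}}^4\lesssim(\epsilon^2N)^{1/4}m^2\leq\delta^5\leq\theta^5.\qedhere
\]
\end{proof}

\subsection{Dispersion of the high frequencies}\label{sec:disp}

The constant $C_0$ does not depend on the parameters in \eqref{param}. We can therefore fix a power of two
\begin{equation}\label{K}
K\geq\max\{2\ell^2,\ 2C_0+6\}.
\end{equation}
The annulus $\frac12\leq|\xi|\leq2$ is covered by the $2d$ open sets $\{\pm\xi_j>\frac14\}$. A partition of unity gives
\[
P_\Lambda=\sum_{j,\pm}\Pi_\Lambda^{j,\pm}.
\]
Each $\Pi_\Lambda^{j,\pm}$ has a real symbol $\pi^{j,\pm}(\xi/\Lambda)$, with $\pi^{j,\pm}\in C_c^\infty$ supported where $\pm\xi_j\geq\frac14$ and $|\xi|\ge\frac12$. It satisfies $\|\Pi_\Lambda^{j,\pm}f\|_{L^2}\leq\|P_\Lambda f\|_{L^2}$.

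\begin{lemma}[Smoothing with a moving weight]\label{lem:smooth}
Let $\Lambda>K\lambda$, $\Pi=\Pi_\Lambda^{j,\pm}$, $y\in\R^d$ and
\[
\rho(t,x)=\rho_j(t,x_j)+\rho_j(t,x_j+y_j).
\]
Let $t_0=\min I$, and let $v$ solve
\[
(i\pa_t+\Delta)v=\Pi(f_1+f_2),\qquad v(t_0)=\Pi v_0,
\]
where $|f_1|\leq\rho^{1/2}g$. Then
\[
\|v\|_{S(I)}+\|\rho^{1/2}v\|_{L^2_{t,x}}\lesssim\|\Pi v_0\|_{L^2}+\|g\|_{L^2_{t,x}}+\|f_2\|_{L^{r'}_{t,x}}.
\]
\end{lemma}

\begin{proof}
{\bf Step 1: The flux inequality.} Let $(i\pa_t+\Delta)v=f$, where $v$ has spectrum in the support of the symbol of $\Pi$. We claim that
\begin{equation}\label{flux}
\|\rho^{1/2}v\|_{L^2_{t,x}}^2\lesssim\|v\|_{L^\infty_tL^2_x}^2+\int_I\int|v||f|\,dx\,dt.
\end{equation}
Put $a(t,x)=a_j(t,x_j)+a_j(t,x_j+y_j)$, so that $\pa_ja=\rho$. The local conservation of mass for $v$ reads
\[
\frac d{dt}\int a|v|^2=\int\pa_ta\,|v|^2+2\int\rho\,\Im(\bar v\,\pa_jv)+2\int a\,\Im(\bar vf).
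\]
By \eqref{rho}, $\rho$ is a superposition, with nonnegative coefficients, of the functions $\phi_\tau^2$, where $\phi_\tau(x)=\phi(\lambda(x_j-\tau))$. The product $\phi_\tau v$ has spectrum in $\pm\xi_j\geq\frac\Lambda4-\lambda$. Since $\phi_\tau$ is real, Plancherel's theorem gives
\[
\pm\int\phi_\tau^2\,\Im(\bar v\,\pa_jv)=\pm\Im\int\overline{\phi_\tau v}\;\pa_j(\phi_\tau v)\geq\Big(\frac\Lambda4-\lambda\Big)\int\phi_\tau^2|v|^2.
\]
Combining this with Lemma \ref{lem:weight}$(i)$ and $(ii)$, we obtain
\[
\pm\frac d{dt}\int a|v|^2\geq\Big(\frac\Lambda2-2\lambda-C_0\lambda\Big)\int\rho|v|^2-2\sigma(t)\|v\|_{L^2}^2-C\int|v||f|.
\]
The first coefficient is at least $1$ by \eqref{K}. Integrating over $I$ proves \eqref{flux}.

{\bf Step 2: The case $f_1=0$.} Lemma \ref{lem:str} bounds $\|v\|_{S(I)}$. Then \eqref{flux} and H\"older's inequality bound $\|\rho^{1/2}v\|_{L^2_{t,x}}$. This argument applies equally well when the data are prescribed at $\max I$.

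{\bf Step 3: The case $f_2=0$, $v_0=0$.} The kernel of $\Pi$ is a Schwartz function at scale $1/\Lambda\leq1/\lambda$. By Lemma \ref{lem:weight}$(i)$, convolution with its modulus, or with the reflection of its modulus, is bounded on $L^2(\rho\,dx)$ uniformly in $t$. Hence
\[
\int_I\int|v||\Pi f_1|\lesssim\|\rho^{1/2}v\|_{L^2_{t,x}}\|g\|_{L^2_{t,x}}.
\]
The $L^2$ identity for $v$ and \eqref{flux} now give
\[
\|v\|_{L^\infty_tL^2_x}^2+\|\rho^{1/2}v\|_{L^2_{t,x}}^2\lesssim\|\rho^{1/2}v\|_{L^2_{t,x}}\|g\|_{L^2_{t,x}}.
\]
The left side is finite, because $\rho$ is bounded and $I$ is compact. So it is $O(\|g\|_{L^2_{t,x}}^2)$.

For the $L^r$ norm we argue by duality. Given $h\in L^{r'}_{t,x}$, let $z$ solve $(i\pa_t+\Delta)z=\Pi h$ with $z(\max I)=0$. Since $\Pi$ is self-adjoint, Step 2 yields
\[
\Big|\int_I\int v\bar h\Big|=\Big|\int_I\int f_1\bar z\Big|\leq\|g\|_{L^2_{t,x}}\|\rho^{1/2}z\|_{L^2_{t,x}}\lesssim\|g\|_{L^2_{t,x}}\|h\|_{L^{r'}_{t,x}}.
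\]
The general case follows from Steps 2 and 3 by linearity.
\end{proof}

\begin{proposition}[Gain at the next frequency]\label{prop:gain}
Assume \eqref{hyp}, and let $t_0=\min I$. Then
\begin{equation}\label{gain}
\cS_{K\lambda}(I)+\theta^{-1}\cZ_{K\lambda}(I)\lesssim\|u_{>1}(t_0)\|_{\Hc}+\theta\,\cZ_\lambda(I).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda>K\lambda$, and fix $j$, a sign and $y\in\R^d$. Let $\Pi$ and $\rho$ be as in Lemma \ref{lem:smooth}. By Lemma \ref{lem:para}, $v=\Pi u$ solves $(i\pa_t+\Delta)v=\Pi f^\Lambda$.

By \eqref{K} we have $\Lambda/\ell\geq2\ell\lambda$, and so $P_{\leq\Lambda/\ell}w=w$. Hence
\[
U^\Lambda\lesssim|w|^k+|u_{>\ell\lambda}|^k+|P_{\leq\Lambda/\ell}u_{>\ell\lambda}|^k.
\]
By \eqref{holder}, \eqref{embed} and \eqref{hyp}, the last two terms have $L^{d+2}_{t,x}$ norm $O(\theta^k)$. Together with Lemma \ref{lem:weight}$(iii)$, this gives a function $b\geq0$ such that
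\begin{equation}\label{dom}
U^\Lambda(t,x)+|u(t,x+y)|^k\lesssim\theta\rho(t,x)^{1/2}+b(t,x),\qquad\|b\|_{L^{d+2}_{t,x}}\lesssim\theta.
\end{equation}
Let $f_1$ be the restriction of $f^\Lambda$ to the set $\{b\leq\theta\rho^{1/2}\}$, and let $f_2=f^\Lambda-f_1$. By Lemma \ref{lem:para} and \eqref{holder},
\[
|f_1|\lesssim\theta\rho^{1/2}g^\Lambda,\qquad\|f_2\|_{L^{r'}_{t,x}}\lesssim\theta\|g^\Lambda\|_{L^2_{t,x}}.
\]
Lemma \ref{lem:smooth} and the bound for $g^\Lambda$ in Lemma \ref{lem:para} give
\[
\|v\|_{S(I)}+\|\rho^{1/2}v\|_{L^2_{t,x}}\lesssim\|u_\Lambda(t_0)\|_{L^2}+\theta\|u_{>\Lambda/\ell}\|_{W(I)}.
\]
Using \eqref{dom} once more,
\[
\big\||u(t,x+y)|^kv\big\|_{L^2_{t,x}}\lesssim\theta\big(\|\rho^{1/2}v\|_{L^2_{t,x}}+\|v\|_{L^r_{t,x}}\big).
\]
All constants are independent of $y$. We take the supremum over $y$ and sum over $j$ and the sign, to get
\[
\|u_\Lambda\|_{S(I)}+\theta^{-1}\|u_\Lambda\|_{W(I)}\lesssim\|u_\Lambda(t_0)\|_{L^2}+\theta\sum_{\Lambda'>\Lambda/\ell}\|u_{\Lambda'}\|_{W(I)}.
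\]
Multiply by $\Lambda^{s_c}$ and take the square sum over $\Lambda>K\lambda$. Only frequencies $\Lambda'>\lambda$ occur, and $s_c>0$, so Young's inequality gives \eqref{gain}.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:main}}

We now iterate Proposition \ref{prop:gain}.

\begin{lemma}[Long time estimates]\label{lem:long}
Let $0\leq i\leq J$. If $n(I)\leq N^{2i}$, then
\begin{equation}\label{long}
\cS_{K^i}(I)\leq N^{-7},\qquad\cZ_{K^i}(I)\leq N^{-12}.
\end{equation}
\end{lemma}

\begin{proof}
The case $i=0$ follows from Lemma \ref{lem:local}, since $\delta=N^{-8}$.

Assume the statement for some $i<J$, and let $n(I)\leq N^{2i+2}$. Divide $I$ into $N^2$ intervals, each with $n\leq N^{2i}$. With $\lambda=K^i$, subadditivity gives
\[
\cS_\lambda(I)\leq N^{-5}=\theta,\qquad\cZ_\lambda(I)\leq N^{-10}=\theta^2.
\]
This is \eqref{hyp}. By Proposition \ref{prop:gain} and \eqref{high},
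\[
\cS_{K\lambda}(I)+N^5\cZ_{K\lambda}(I)\leq C(\delta+\theta^3)\leq2CN^{-8},
\]
with $C$ independent of $i$. Since $N\geq2C$, this is \eqref{long} for $i+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boot}]
Let $I=[0,T^+]$. By Lemma \ref{lem:count}, $n(I)\leq N^{2J}$. So \eqref{long} holds on all of $I$ with $i=J$.

{\bf The energy.} Apply \eqref{aclglobal} with $\lambda=N/\ell\geq K^J$, so that $w=u_{\leq N}$. Together with \eqref{dataN}, it gives
\[
\sup_{t\in I}E(u_{\leq N}(t))\lesssim N^{-6}\delta^2+N^2\cZ_{K^J}(I)^2\lesssim N^{-22}.
\]

{\bf The high frequencies.} By \eqref{long}, hypothesis \eqref{hyp} holds with $\lambda=K^J$, and $K\lambda=N$. This time $t_0=0$, so we may use \eqref{data} in \eqref{gain}. With \eqref{embed} we obtain
\[
\sup_{t\in I}\|u_{>N}(t)\|_{\Hc}\lesssim\cS_N(I)\lesssim\delta^{3/2}+\theta N^{-12}\lesssim N^{-12}.
\]
The left side of \eqref{boot} is therefore $O(N^{-22})$. For large $N$ this is at most $\frac12N^{-16}=\frac12\delta^2$.

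{\bf The spacetime bound.} Divide $I$ into at most $1+n(I)$ intervals, each with $n\leq1$. By Lemmas \ref{lem:local} and \ref{lem:count},
\[
\|u\|_{L^q(I\times\R^d)}^q\lesssim\delta^q(1+n(I))\lesssim m^{q/2}.\qedhere
\]
\end{proof}

This proves Proposition \ref{prop:main}, and with it Theorems \ref{thm:main} and \ref{thm:weight}.

\end{document}
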